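\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\p}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\TT}{{\mathbb T}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\codim}{\operatorname{codim}}

\title{Higher Fano manifolds and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
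\begin{abstract}
We prove that a minimal family of rational curves on a $3$-Fano
manifold is a projective space or a weighted complete intersection.
As applications, minimal families on $r$-Fano manifolds are
$(r-1)$-Fano, and $3$-Fano manifolds of Picard number one covered by
lines are weighted complete intersections.
\end{abstract}
\maketitle

\section{Introduction}
All varieties are defined over $\C$. A Fano manifold $X$ is called
{\em $r$-Fano} if, for $1\leq k\leq r$, the Chern character
$\ch_k(X)$ is positive on every $k$-dimensional subvariety. For $r=2$
this condition goes back to de Jong and Starr \cite{dJS}. Araujo and
Castravet \cite{AC} studied it by means of a minimal family $H_x$ of
rational curves through a general point $x\in X$. They proved that
$H_x$ is Fano if $X$ is $2$-Fano, and $2$-Fano if $X$ is $3$-Fano.
Suzuki \cite{Suz} and Nagaoka \cite{Nag} then showed, under
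assumptions on $\dim H_x$, that the iterated minimal families of an
$r$-Fano manifold remain Fano for $r-1$ steps.

Two problems were left open by Araujo, Beheshti, Castravet, Jabbusch,
Makarova, Mazzon, Taylor and Viswanathan in \cite[\S 1]{ABC}. The
first is whether $H_x$ is $(r-1)$-Fano whenever $X$ is $r$-Fano. They
obtained the case $r=4$ under an extra numerical hypothesis. The second
is whether there are $3$-Fano manifolds other than weighted complete
intersections, or at least whether some $r$ independent of the
dimension rules out other $r$-Fano manifolds. They showed that there
are no further $3$-Fano manifolds among rational homogeneous spaces of
Picard number one, nor among $n$-folds of index at least $n-2$.

Our main result (cf. Thm. \ref{main}) says that on any $3$-Fano
manifold, $H_x$ is a projective space or a weighted complete
intersection of low degree. This solves the first problem
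affirmatively for all $r$ (cf. Cor. \ref{inductive}). We then solve
the second one for manifolds of Picard number one covered by lines,
meaning curves of degree one for an ample and globally generated line
bundle. Such a manifold, if $3$-Fano, is a weighted complete
intersection (cf. Thm. \ref{class}), and the number $3$ is optimal.
For arbitrary Fano manifolds we do not settle the second problem.

The proof takes place on the variety $Y$ of lines through a general
point of $H_x$. Positivity of $\ch_3(X)$ bounds the coindex of $Y$ in
terms of the dimension of its ambient space, and a theorem of Zak
bounds the latter. This puts $Y$ in a range where we can prove
Hartshorne's conjecture (section 3). In section 4 we show how to go
back from a variety of lines to the manifold. The technique of applying
Zak's theorems to an iterated variety of lines is used in \cite{Fu} to
characterize hyperquadrics.

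\section{Preliminaries}

A polarized manifold $(X,A)$ is a {\em weighted complete intersection}
if the graded ring $\bigoplus_kH^0(X,kA)$ is a complete intersection.
We say that it has {\em type $(b_1,\dots,b_c)$}, with $b_j\geq1$, if
this ring presents $X$ as a complete intersection of degrees
$b_1+1,\dots,b_c+1$ in $\p(1^{\dim X+1},b_1,\dots,b_c)$. The
presentation need not be minimal.

Let $\pi:U\to S$ be a $\p^1$-bundle with a section $\sigma$ over a
smooth variety. Let $f:U\to X$ be a morphism to a manifold such that
$-f^*K_X$ has degree $d+2$ on the fibres. Put
$$T=\pi_*f^*,\quad \psi=-c_1(N_{\sigma|U}),\quad
\lambda=T(\ch_2(X)),\quad \cN=f^*T_X-T_\pi .$$
Since $c_1(T_\pi)=2\sigma+\psi$ has square $\psi^2$, we have
$e^{-\sigma}\td(T_\pi)=\psi/(1-e^{-\psi})$, and
Grothendieck--Riemann--Roch gives
\begin{equation}\label{grr}
\ch(R\pi_*\cN(-\sigma))=\frac{\psi}{1-e^{-\psi}}\,T(\ch(X))-1-e^{\psi}.
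\end{equation}
In degrees one and two this reads
\begin{align}
c_1(R\pi_*\cN(-\sigma))&=\lambda+\frac d2\psi,\label{grr1}\\
\ch_2(R\pi_*\cN(-\sigma))&=T(\ch_3(X))+\frac12\lambda\psi
+\frac{d-4}{12}\psi^2.\label{grr2}
\end{align}

A {\em minimal family} on a Fano manifold $X$ is a proper irreducible
component $H=H_x$ of the normalized space of rational curves through a
general point $x$. It is smooth, and its tangent map to $\p(T_xX)$ is
a finite morphism \cite{Keb}. We polarize it by the pull-back $L$ of
$\O(1)$. For $S=H$ we have $d=\dim H$, $\psi=L$ and
$R\pi_*\cN(-\sigma)=T_H$, so that \eqref{grr} is
\cite[Prop. 1.3]{AC}. In this case $T$ takes positive classes to
positive classes.

\begin{Prop}\label{AC}{\rm (\cite[Th. 1.4]{AC}, \cite[\S 2]{ABC})}
Let $(H,L)$ be a minimal family of dimension $d\geq1$ on a $2$-Fano
manifold $X$. Then $-2K_H-dL$ is ample, and $\Pic(H)=\Z L$ unless
$(H,L)$ is
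$$(\p^d,\O(2)),\quad(\p^1,\O(3)),\quad
(\p^{d/2}\times\p^{d/2},\O(1,1)),$$
or belongs to one of four series in which $d\geq3$ is odd, $\rho(H)=2$,
and some curve of $L$-degree one has anticanonical degree $(d+1)/2$.

If $X$ is $3$-Fano and $d\geq2$, then $H$ is $2$-Fano and $\rho(H)=1$.
\end{Prop}

Let $A$ be an ample and globally generated line bundle on an
$n$-dimensional Fano manifold $X$. A {\em line} is a curve $\ell$ with
$A\cdot\ell=1$. The morphism given by $|A|$ maps it isomorphically onto
a line. A {\em covering family} $V$ is an irreducible component of the
Hilbert scheme of lines whose members cover $X$. For general $x\in X$,
each member of $V$ through $x$ is free, and its normal bundle injects
into that of its image. Hence
$$T_X|_\ell\simeq\O(2)\oplus\O(1)^{d}\oplus\O^{n-1-d}.$$
These lines form a smooth, possibly disconnected, subvariety
$\cC_x\subset\p(T_xX)$ of dimension $d$. Its embedded tangent space
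$\TT_{[\ell]}\cC_x$ is given by the positive part of $T_X|_\ell$ (see
\cite{Hwa}). Its components are minimal families, and they are
permuted transitively by monodromy. If the fibres of $\pi$ are mapped
isomorphically onto lines, then $\cN=f^*T_X/T_\pi$ is a vector bundle
and
\begin{equation}\label{kappa}
\kappa:=T(A^2)=\psi+2\eta,\quad\text{where }\eta=\sigma^*f^*A .
\end{equation}

\begin{Lem}\label{cover}
Assume $\rho(X)=1$. Let $\nu:X'\to X$ be a finite cover of degree $>1$,
with $X'$ normal and irreducible. For general $[\ell]\in V$, the curve
$\nu^{-1}(\ell)$ is smooth and has a component of degree $>1$ over
$\ell$.
\end{Lem}
\begin{proof}
As $X$ is simply connected, $\nu$ is branched along a non-zero, hence
ample, divisor. A general member of a family of free curves meets this
divisor transversally and only at general points. Over these points
$\nu$ has the local form
$(z_1,\dots,z_n)\mapsto(z_1^k,z_2,\dots,z_n)$, with $k>1$ on some
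sheet.
\end{proof}

\begin{Prop}\label{HM}{\rm (\cite{HM}, \cite[\S 2]{Hwa})}
Assume $\rho(X)=1$, and let $\p(W)$ be the linear span of $\cC_x$ for
general $x$. If the tangent lines of $\cC_x$ span $\bigwedge^2W$, then
$W=T_xX$.
\end{Prop}

This applies when $\cC_x$ is a linear space. It also applies when
$\cC_x$ is {\em conically connected}, i.e. it is irreducible and two
general points lie on a smooth conic in it. Indeed, the tangent lines
of a conic in $\p(\C^3)$ span $\bigwedge^2\C^3$.

We call an $m$-dimensional Fano manifold $Y\subset\p^N$ {\em prime} if
the hyperplane class $h$ generates $\Pic(Y)$. Its {\em coindex} $e$ is
defined by $-K_Y=(m+1-e)h$. By Kobayashi--Ochiai, $e\geq0$, with
equality only for linear spaces. The secant defect of $Y$ is
$\delta=2m+1-\dim SY$, where $SY$ is the secant variety.

\begin{Prop}\label{Zak}{\rm (\cite[Cor. I.1.8, Th. V.2.3]{Zak}, see
also \cite{Fan})}
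Let $Y\subsetneq\p^N$ be a non-degenerate manifold of dimension $m$.
\begin{enumerate}
\item[(i)] The contact locus of $Y$ with any hyperplane has dimension
at most $N-m-1$.
\item[(ii)] If $\delta>0$, then
$N+1\leq\sum_{k\geq0}\max\{m+1-k\delta,0\}$.
\end{enumerate}
\end{Prop}

\begin{Lem}\label{span}
Let $Y\subset\p^N$ be a non-degenerate prime Fano manifold of coindex
$e\geq1$ and dimension $m\geq3e-2$. Then $Y$ is covered by lines and
conically connected, and
$$N\leq\max\{m+2e-1,\ 6e-4\}.$$
\end{Lem}
\begin{proof}
We have $m\geq3$, and the index exceeds $2m/3$. So $Y$ is covered by
lines, and it is conically connected by \cite[Th. 3.14]{HK} and
\cite[Prop. 2.4]{IR}. By \cite[Prop. 3.2]{IR2}, a general connecting
conic has anticanonical degree at most $m+\delta$. Thus
$\delta\geq m+2-2e>0$. In Prop. \ref{Zak} (ii) the terms with $k\geq3$
vanish, and the others add up to at most
$(m+1)+(2e-1)+\max\{4e-3-m,0\}$.
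\end{proof}

We shall use weak positivity in the following form. It follows from
\cite[Th. 4.13]{Cam} or \cite[Th. 1.1]{Fuj}, applied on a log
resolution after discarding the vertical part of the boundary.

\begin{Prop}\label{weak}
Let $\cY\to B$ be a fibration of a projective manifold over a smooth
curve, with general fibre $C$, and let $\Delta$ be an effective
$\Q$-divisor. If $(C,\Delta|_C)$ is log canonical and a positive
multiple of $K_C+\Delta|_C$ has a section, then $K_{\cY/B}+\Delta$ is
pseudo-effective.
\end{Prop}

\section{Prime Fano manifolds of small coindex}

The aim of this section is a case of Hartshorne's conjecture on
complete intersections. Among Fano manifolds, the conjecture is known
for those defined by quadrics \cite{IR3} and for those whose degree is
less than their dimension \cite{Fed}. We need instead a condition
linear in the coindex. The second contraction of a Fano projective
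bundle is used to prove splitting theorems in \cite{APW}. The arguments
below for the ampleness of the twisted normal bundle and for finding a
Chern root appear in \cite{Fed}. We combine them with the following
consequence of \cite{dCM}.

\begin{Lem}\label{lef}
Let $\varphi:P\to P'$ be a morphism from a projective manifold to a
projective variety, and $D$ the pull-back of an ample divisor. Suppose
that $0\neq g\in H^j(P,\Q)$ and $D^kg=0$. Then some irreducible
subvariety $W\subset P$ satisfies
$$2\codim W+\dim\varphi(W)<j+k.$$
\end{Lem}
\begin{proof}
The minimum of the left hand side is
$w=2\dim P-\dim(P\times_{P'}P)\leq\dim P$. Assume $j+k\leq w$. If
$w<\dim P$, replace $P$ by a general hyperplane section. The dimension
of the diagonal drops by one, and that of its complement in the fibre
product by at least two. So $w$ does not decrease. The class $g$ stays
non-zero by the weak Lefschetz theorem. We may therefore assume
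$w=\dim P$, i.e. that $\varphi$ is semismall. Then $D^{\dim P-j}$ is
injective on $H^j(P,\Q)$ by \cite[Th. 2.3.1]{dCM}, a contradiction.
\end{proof}

\begin{Thm}\label{ci}
A prime Fano manifold $Y\subset\p^N$ of coindex $e$ and dimension
$m\geq4e-1$ is a complete intersection.
\end{Thm}
\begin{proof}
We may assume that $Y$ is non-degenerate of codimension $c\geq2$. By
Lemma \ref{span}, $c\leq2e-1$.

Let $E$ be a nef bundle on $Y$ of rank $r\geq2$, with $c_1(E)=\beta h$
and $\beta\leq e$. Let $P=\p(E)$ be its bundle of rank one quotients,
with tautological class $\xi$. Then
$$-K_P=r\xi+(m+1-e-\beta)h,\qquad m+1-e-\beta\geq m+1-2e\geq2e.$$
So $P$ is Fano with $\rho(P)=2$. Let $\varphi$ be its second elementary
contraction, and $C$ a contracted rational curve of minimal
anticanonical degree. The fibres of $\varphi$ are finite over $Y$. By
the Ionescu--Wi\'sniewski inequality \cite[Th. 1.1]{Wis}, a non-trivial
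fibre $\Phi$ satisfies
\begin{equation}\label{IW}
m\geq\dim\Phi\geq-K_P\cdot C-1\geq r\,\xi\cdot C+(m+1-2e)\,h\cdot C-1.
\end{equation}

{\em Step 1: $N_{Y|\p^N}(-1)$ is ample and $c\leq e$.} This bundle is
globally generated with $c_1=eh$, so we can take it for $E$. If it is
not ample, then $\xi\cdot C=0$. So $\Phi$ is contracted by the conormal
map $P\to(\p^N)^*$. But $\dim\Phi\geq2e-1\geq c$, contrary to
Prop. \ref{Zak} (i).

Now let $E$ be any ample bundle as above, and put $a=\xi\cdot C\geq1$.
Since $2(m+1-2e)\geq m+1$, \eqref{IW} forces $h\cdot C=1$. Hence
$D=\xi-ah$ is the pull-back by $\varphi$ of an ample line bundle, and
$F=E(-a)$ is nef. In particular $r\leq ra\leq\beta\leq e$. For the
twisted normal bundle this gives $c\leq e$.

{\em Step 2: for $E$ ample, $\varphi$ has a fibre of dimension $m$.}
We have $2r\leq2e\leq m-c$. By Barth's theorem \cite{Bar},
$H^{2j}(Y,\Q)=\Q h^j$ for $j\leq r$. So the classes in $H^{2j}(P,\Q)$,
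$j\leq r$, are polynomials in $h$ and $D$. Moreover the Grothendieck
relation $\sum_j(-1)^jc_j(F)D^{r-j}$ is a form of degree $r$ in
$\Q[h,D]$, and it generates the kernel of $\Q[h,D]\to H^*(P,\Q)$ in
degrees $\leq m$. Write it as $D^\mu g$, with $g$ prime to $D$.

On $\Phi$, which has dimension $\geq r$, we have $D=0$ and $h^r\neq0$.
Hence $\mu\geq1$, and so $g\neq0$ in $H^{2(r-\mu)}(P,\Q)$. Lemma
\ref{lef} gives an irreducible $W\subset P$ such that, with
$q=\codim W$ and $t=\dim\varphi(W)$,
$$2q+t\leq2r-\mu-1.$$
Let $m-s$ be the dimension of the general fibre of $W\to\varphi(W)$,
so that $s\geq0$. Then $q+t=r-1+s$, whence
$$q+s\leq r-\mu.$$
Thus $[W]$ is represented by a non-zero form $u(h,D)$ of degree $q$.
The form $D^{t+1}u$ vanishes in cohomology, and its degree is
$r+s\leq2r\leq m$. Therefore $g$ divides $u$. This gives $q\geq r-\mu$
and $s=0$.

{\em Step 3: for $E$ ample, $F$ has a quotient $\O_Y$.} An
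$m$-dimensional component of a fibre of $\varphi$ is a finite cover of
$Y$ on which $F$ has a trivial quotient of rank one. Passing to the
normalized Galois closure $Y'\to Y$, with group $G$, we get a nowhere
zero section $v$ of $F^\vee_{Y'}$. Since $F$ is nef, a section of
$F^\vee_{Y'}$ vanishing at a point vanishes on all curves through that
point, hence everywhere. If $\gamma\in G$ has a fixed point, then
$\gamma v-v$ vanishes there, so $\gamma v=v$. Such elements generate
$G$, because $Y$ is simply connected. Thus $v$ descends to a surjection
$F\to\O_Y$.

{\em Step 4: conclusion.} The kernel $F'$ of this surjection is a
quotient of $\bigwedge^2F$, hence nef. So $E$ is an extension of
$\O_Y(a)$ by the ample bundle $F'(a)$, whose first Chern class is
$(\beta-a)h$. By Kodaira vanishing, $H^1(Y,\O_Y(k))=0$ for all $k$.
Induction on the rank shows that $E$ is a sum of line bundles. In
particular $N_{Y|\p^N}=\bigoplus_{j=1}^c\O_Y(d_j)$.

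The rest is well known (cf. \cite{Fal}). The same vanishing lifts the
$j$-th inclusion $\O_Y\to N^\vee_{Y|\p^N}(d_j)$ to a section of
$\O(d_j)$ on the formal completion of $\p^N$ along $Y$. Such a section
is a polynomial \cite[Ch. V]{Har}. The scheme defined by these $c$
polynomials is connected and coincides with $Y$ near $Y$, so it is $Y$.
\end{proof}

\section{Manifolds covered by lines}

In this section $X$ is an $n$-dimensional Fano manifold with
$\rho(X)=1$, $A$ is ample and globally generated, and $V$ is a covering
family of lines, with $\dim\cC_x=d$ for general $x$.

In general $\cC_x$ may be reducible. We first exclude this under a
positivity assumption on $\ch_2(X)$, by comparing the virtual canonical
class of a space of lines (cf. \cite{dJS2}) with the actual one.

\begin{Prop}\label{irr}
Let $\theta\geq0$ be a rational number such that $\ch_2(X)-\theta A^2$
is non-negative on surfaces. Let $e\geq0$ be an integer such that, for
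general $x$, each component $C$ of $\cC_x$ satisfies
\begin{equation}\label{cone}
\dim(C\cap\TT_pC)\geq d-e\quad\text{for all }p\in C.
\end{equation}
If $2e<\frac d2+\theta+2$, then $\cC_x$ is irreducible.
\end{Prop}

Note that \eqref{cone} holds if $C$ is covered by lines and
$-K_C=\O_C(d+1-e)$. In that case the lines in $C$ through any point
form a family of dimension at least $d-1-e$.

\begin{proof}
Let $\nu:X'\to X$ be the finite part of the Stein factorization of the
evaluation map of the normalized universal family over $V$. For general
$y\in X$, the points of $\nu^{-1}(y)$ correspond to the components of
$\cC_y$. Suppose $\deg\nu>1$. Fix a general $[\ell]\in V$. By Lemma
\ref{cover}, $\nu^{-1}(\ell)$ has a smooth component $B$ of degree
$k\geq2$ over $\ell$.

A general point of $B$, lying over $y\in\ell$, gives a component $C_1$
of $\cC_y$. It is different from the component $C_2$ containing
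$[\ell]$, because $y\mapsto C_2$ is a section of $\nu$ over $\ell$.

Let $\cZ\to\ell$ be the scheme of lines on $X$ with a marked point on
$\ell$. The varieties $C_1$ sweep out an irreducible component
$\cY_0\subset\cZ$ of dimension $d+1$, and $\cZ\to\ell$ is smooth along
the general $C_1$. Let $\cY_1$ be the normalization of $\cY_0$, and
$\cY\to\cY_1$ a resolution which is an isomorphism over the smooth
locus. We get a fibration $\cY\to B$ with general fibre $C_1$. The
family of pointed lines over $\cY$ defines classes
$\lambda,\psi,\kappa,\eta$ as in section 2. Here $\eta$ is the
pull-back of $\O_\ell(1)$.

Let $\Gamma\subset\cY_1$ be a general complete intersection curve. It
avoids the singular locus, so we view it in $\cY$. It has non-negative
degree on pseudo-effective divisors, and $\eta\cdot\Gamma>0$.

{\em An upper bound.} The complex $R\pi_*\cN(-\sigma)$ is the
tangent-obstruction complex of $\cZ$ over $\ell$. Thus $\cZ$ is locally
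the zero scheme of some number $s$ of functions on a variety smooth
over $\ell$ of relative dimension $d+s$, and their relative Jacobian
matrix represents this complex. Add to these functions general elements
of the square of the ideal of $\cY_0$. They then define a complete
intersection $\cZ'$ having $\cY_0$ as a generically reduced component,
and the Jacobian matrix along $\cY_0$ is unchanged.

The trace map of the finite morphism $\cY_1\to\cZ'$ sends sections of
$\omega_{\cY_1}$ to sections of $\omega_{\cZ'}$. Hence the generic
identification of $\omega_{\cY_1/\ell}$ with
$(\det R\pi_*\cN(-\sigma))^{-1}$ extends to a morphism from the first
sheaf to the second over the smooth locus of $\cY_1$. By \eqref{grr1},
$$\Big(K_{\cY/\ell}+\lambda+\frac d2\psi\Big)\cdot\Gamma\leq0.$$
The ramification divisor of $B\to\ell$ has degree at least
$2k-2\geq k$. Consequently
\begin{equation}\label{upper}
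\Big(K_{\cY/B}+\lambda+\frac d2\psi\Big)\cdot\Gamma\leq-\eta\cdot\Gamma.
\end{equation}

{\em A lower bound.} The line bundle $\psi$ is a quotient of the
pull-back of
$\Omega_X|_\ell=\O^{n-1-d}\oplus\O(-1)^d\oplus\O(-2)$. The sections of
$\Omega_X|_\ell(1)$ generate the conormal bundle of $\ell$. Since
$[\ell]\notin C_1$, they give a linear system
$\Lambda_1\subset|\psi+\eta|$ without base points on $C_1$. The
sections of $\Omega_X|_\ell$ give a system $\Lambda_0\subset|\psi|$
whose base scheme on $C_1$ is $C_1\cap\TT_{[\ell]}C_2$.

Let $p$ be a point of this scheme, and put
$\Pi=\TT_pC_1\cap\TT_{[\ell]}C_2$. If $\dim\Pi\geq2e$, then by
\eqref{cone} both $C_1$ and $C_2$ meet $\Pi$ in codimension at most
$e$, and so they meet each other. This is impossible, as $\cC_y$ is
smooth. Thus $\dim\Pi\leq2e-1$. So at $p$ the base ideal contains at
least $d-2e+1$ functions with independent differentials, and its log
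canonical threshold is at least this number. Put
$$\alpha=\max\Big\{0,\ \min\Big\{\frac d2,\ d-2e+1\Big\}\Big\},\qquad
\beta=\frac d2+\theta-\alpha\geq0.$$
The hypothesis on $e$ gives $\alpha>\frac d2-\theta-1$, that is,
$\beta-2\theta<1$.

The class $\lambda-\theta\kappa$ is nef by assumption. Let $M$ be ample
on $\cY$ and let $\epsilon>0$ be rational. Take for $\Delta$ the sum of
$\alpha$ times an average of many general members of $\Lambda_0$,
$\beta$ times such an average for $\Lambda_1$, and a general effective
$\Q$-divisor in the ample class $\lambda-\theta\kappa+\epsilon M$. Then
$(C_1,\Delta|_{C_1})$ is log canonical, and by \eqref{kappa}
$$\Delta\equiv\lambda+\frac d2\psi+(\beta-2\theta)\eta+\epsilon M.$$
By \eqref{grr1}, $K_{C_1}+\Delta|_{C_1}\equiv\epsilon M|_{C_1}$ is
ample. Applying Prop. \ref{weak} and letting $\epsilon\to0$, we get
$$\Big(K_{\cY/B}+\lambda+\frac d2\psi\Big)\cdot\Gamma\geq
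-(\beta-2\theta)\,\eta\cdot\Gamma>-\eta\cdot\Gamma,$$
which contradicts \eqref{upper}.
\end{proof}

Next we recover $X$ from its variety of lines. For manifolds defined by
quadrics, a result of this kind is proved in \cite{IR3}. The last part
of our argument follows the proof of the Cartan--Fubini extension
theorem in \cite{HM2}.

\begin{Prop}\label{rec}
Suppose that, for general $x$, $\cC_x\subset\p^{n-1}$ is a complete
intersection of dimension $d\geq2$ and degrees $b_1+1,\dots,b_c+1$,
with all $b_j\geq1$. Then $(X,A)$ is a weighted complete intersection
of type $(b_1,\dots,b_c)$.
\end{Prop}
\begin{proof}
Let $F_1,\dots,F_c\in\C[x_1,\dots,x_n]$ be the equations of $\cC_x$,
and let $Z=\Proj\C[x_0,\dots,x_n]/(F_1,\dots,F_c)$ be the cone over it.
The evaluation map $f:U\to X$ of the family over $\cC_x$ contracts
$\sigma$, so it factors through the normal variety $Z$. The composite
of $Z\to X$ with the morphism given by $|A|$ is the linear embedding of
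$Z$ in the embedded tangent space at $x$. So $Z\to X$ is a closed
embedding. Its normal sheaf $N_{Z|X}$ is locally free, since $Z$ is a
local complete intersection.

Let $T^+\subset f^*T_X$ be the subbundle formed by the positive parts
on the lines. The quotient $f^*T_X/T^+$ is trivial on each line. So it
is the pull-back of its restriction to $\sigma$, which is
$N_{\cC_x|\p^{n-1}}(-1)$. Away from the vertex we have $T^+=T_Z$. Hence
$$N_{Z|X}\simeq\bigoplus_j\O_Z(b_j)$$
away from the vertex, and so on all of $Z$ by normality.

Let $\hat X$ be the formal completion of $X$ along $Z$. Filter the ring
$R=\bigoplus_{k\geq0}H^0(\hat X,kA)$ by the order of vanishing along
$Z$. As $H^1(Z,\O_Z(k))=0$ for all $k$, the associated graded ring is
$$\bigoplus_{i,k}H^0\big(Z,\Sym^iN_{Z|X}^\vee\otimes\O_Z(k)\big)=
\C[x_0,\dots,x_n,y_1,\dots,y_c]/(F_1,\dots,F_c),$$
where $y_j$ has degree $b_j$. The filtration is finite in each degree
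because $b_j\geq1$. Thus $R$ is a domain generated by lifts of the
$x_i$ and $y_j$, and each $F_j$ lifts to a homogeneous relation
$G_j\equiv F_j$ modulo $(y_1,\dots,y_c)$. The $G_j$ and the $y_j$
together form a regular sequence. Comparing Hilbert functions gives
$R=\C[x,y]/(G_1,\dots,G_c)$. It remains to prove that $R$ equals its
subring $\bigoplus_kH^0(X,kA)$.

The variety $X^\sharp=\Proj R$ has dimension $n$ and contains $Z$ as
the zero scheme of the $y_j$. The natural map $\hat X\to X^\sharp$ is
the identity on $Z$ and an isomorphism on conormal bundles. So it
identifies $\hat X$ with the completion of $X^\sharp$ along $Z$. The
inclusion of rings therefore defines a dominant rational map
$g:X^\sharp\dashrightarrow X$ which is regular and \'etale along $Z$.

The rulings of $Z$ are free curves in the \'etale locus of $g$. Their
deformations through a general point $z\in X^\sharp$ form a
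$d$-dimensional family, which $g$ maps onto a dense subset of the
irreducible variety $\cC_{g(z)}$. So a general line through a general
point of $X$ lifts isomorphically through each preimage of that point.
Lemma \ref{cover}, applied to the normalization of $X$ in
$\C(X^\sharp)$, shows that $g$ is birational. An element of $R_k$ is
then a rational section of $kA$ on $X$ which is regular along $Z$.
Since $\rho(X)=1$, every prime divisor meets $Z$, so this section has
no poles.
\end{proof}

\section{Higher Fano manifolds}

\begin{Thm}\label{main}
Let $(H,L)$ be a minimal family of dimension $d$ on a $3$-Fano manifold
$X$. Then one of the following holds:
\begin{enumerate}
\item[i)] $(H,L)$ is $(\p^d,\O(1))$, $(\p^d,\O(2))$ or $(\p^1,\O(3))$;
\item[ii)] $\Pic(H)=\Z L$, and $(H,L)$ is a weighted complete
intersection of type $(b_1,\dots,b_c)$, where $c\geq1$ and
$6(b_1+\dots+b_c)\leq d+1$.
\end{enumerate}
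\end{Thm}
\begin{proof}
Suppose that i) does not hold. By Prop. \ref{AC}, $d\geq2$, $H$ is
$2$-Fano, $\Pic(H)=\Z L$, and $-K_H=iL$ with $d/2<i\leq d$. As $H$ is
not a projective space, it is covered by rational curves of
anticanonical degree at most $d$ \cite{CMS}. These are lines for the
globally generated bundle $L$. Fix a covering family of them, and let
$Y\subset\p^{d-1}$ be a component of its variety of lines through a
general point of $H$. Put $m=\dim Y=i-2$, so that
$$d\leq2m+3.$$

By \eqref{grr1}, $T(\ch_2(X))=(m+2-\frac d2)L$. Then \eqref{grr2} gives
\begin{equation}\label{theta}
\ch_2(H)-\theta L^2=T(\ch_3(X)),\qquad
\theta=\frac{m+2}{2}-\frac{d+2}{6}>0,
\end{equation}
and this class is positive on surfaces. Let $\Gamma\subset Y$ be a
curve, and evaluate \eqref{theta} on the surface swept out by the
corresponding lines. Using \eqref{grr1} and \eqref{kappa} for the
family $Y$, whose hyperplane class is $h$, we obtain
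\begin{equation}\label{key}
\frac{-K_Y\cdot\Gamma}{h\cdot\Gamma}>\frac m2+\theta
=m+1-\frac{d+2}{6}\geq\frac{4m+1}{6}.
\end{equation}

Now apply Prop. \ref{AC} to the minimal family $Y$ on $H$. Inequality
\eqref{key} excludes the four series, $(\p^1,\O(3))$, $(\p^m,\O(2))$
for $m\geq2$, and $\p^{m/2}\times\p^{m/2}$ for $m\geq6$. So $Y$ is a
point, a prime Fano manifold, a conic, $\p^1\times\p^1$ or
$\p^2\times\p^2$. In each case $-K_Y=(m+1-e)h$ for an integer $e\geq0$,
where $e=0$ for a point. By \eqref{key},
\begin{equation}\label{six}
6e\leq d+1\leq2m+4.
\end{equation}
In particular $m\geq3e-2$. If $e\geq1$, the conclusions of Lemma
\ref{span} hold for $Y$ in its linear span, except that a conic
contains no line. For the three non-prime cases this is checked
directly. So $Y$ always satisfies \eqref{cone}, with $m$ in place of
$d$, and it is linear or conically connected.

By \eqref{six},
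$$2e<\frac{d+2}{3}<m+3-\frac{d+2}{6}=\frac m2+\theta+2.$$
Prop. \ref{irr}, applied to $(H,L)$, shows that $Y$ is the only
component. By Prop. \ref{HM} it spans $\p^{d-1}$. As $m\leq d-2$, it is
not linear, so $e\geq1$. Therefore
$$6e-2\leq d-1\leq\max\{m+2e-1,\ 6e-4\},$$
which forces $m\geq4e-1$. This rules out the three non-prime cases. By
Thm. \ref{ci}, $Y$ is a complete intersection of dimension $m\geq3$,
say of degrees $b_j+1\geq2$. Adjunction gives $e=\sum b_j$. We conclude
by Prop. \ref{rec} and \eqref{six}.
\end{proof}

The inequality in ii) is sharp: equality holds for the quadric of
dimension $7$ and for cubic hypersurfaces of dimension $26$. We can now
answer the first question of \cite{ABC}.

\begin{Cor}\label{inductive}
Let $X$ be an $r$-Fano manifold, $r\geq2$. Then every minimal family
$H_x$ of positive dimension is $(r-1)$-Fano.
\end{Cor}
\begin{proof}
The case $r=2$ is contained in Prop. \ref{AC}, and all Chern characters
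of a projective space are positive. So we may assume that $H=H_x$ is as
in Thm. \ref{main} ii). The Euler and normal sequences give
$$\ch(H)+1=(d+1)e^L-\sum_j\big(e^{(b_j+1)L}-e^{b_jL}\big).$$
Put $u_k(b)=(b+1)^k-b^k$ and
$v_k(b)=(b+1)^{k+1}-2b^{k+1}+(b-1)^{k+1}$. For $k\geq1$, this formula
and \eqref{grr} yield
\begin{align*}
k!\,\ch_k(H)&=\Big(d+1-\sum_ju_k(b_j)\Big)L^k,\\
(k+1)!\,T(\ch_{k+1}(X))&=\Big(d+2-\sum_jv_k(b_j)\Big)L^k.
\end{align*}
Let $k\leq\min\{r-1,d\}$. The second class is positive, so
$\sum v_k(b_j)\leq d+1$. For $b\geq1$ we have
\begin{align*}
u_k(b)&=\sum_{l\geq1}\Big[\binom{k}{2l-1}b^{k+1-2l}
+\binom{k}{2l}b^{k-2l}\Big]\\
&\leq\sum_{l\geq1}\binom{k+1}{2l}b^{k+1-2l}=\frac{v_k(b)}{2}.
\end{align*}
Hence $\sum u_k(b_j)\leq(d+1)/2$, and $\ch_k(H)$ is a positive multiple
of $L^k$.
\end{proof}

To pass from $H_x$ to $X$, we have to exclude the last two pairs in
Thm. \ref{main} i). The subvarieties swept out by minimal curves
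through $x$ do not suffice for this. We use instead a threefold swept
out by lines meeting a fixed line.

\begin{Lem}\label{veronese}
Let $X$ be a $3$-Fano manifold, $A$ an ample and globally generated
line bundle, and $V$ a covering family of lines. Then a component
$(H,L)$ of $\cC_x$ is neither $(\p^d,\O(2))$ with $d\geq1$ nor
$(\p^1,\O(3))$.
\end{Lem}
\begin{proof}
Suppose that $(H,L)=(\p^d,\O(j))$ is one of these pairs. On the
normalization $M$ of $V$, the class $\kappa$ is ample, and both
$\kappa$ and $2\lambda$ have positive integral degree on every curve. A
line $\Gamma\subset\p^d$ gives a rational curve in $M$, with
$$\kappa\cdot\Gamma=j,\qquad
\lambda\cdot\Gamma=\lambda_0:=d+1-\frac{dj}{2}.$$

Let $[\ell]\in M$ be general. We claim that an effective $1$-cycle
through $[\ell]$ with these degrees is irreducible and reduced. If
$j=3$, this follows from $2\lambda_0=1$. If $j=2$ and the claim fails,
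some curve through $[\ell]$ has $\kappa$-degree one. Its lines sweep
out a surface of $A$-degree one, which is a plane containing $\ell$.
The pencil of lines in this plane through a general $x\in\ell$ is a
curve of $L$-degree one in $H$, which is absurd. By the claim and
\cite[Th. 3.3]{Keb}, the rational curves of these degrees through
$[\ell]$ are immersed at $[\ell]$.

Fix a summand $\O(1)\subset N_{\ell|X}$. For general $y\in\ell$, the
component of $\cC_y$ through $[\ell]$ is a $\p^d$ with tangent space
$H^0(\ell,N_{\ell|X}(-y))$. The summand determines a line
$\Gamma_y\subset\p^d$ through $[\ell]$. Let $S$ be the normalization of
the closure of $\bigcup_y\{y\}\times\Gamma_y$ in $\ell\times M$. By the
claim and \cite[Th. II.2.8]{Kol}, $p:S\to\ell$ is a $\p^1$-bundle whose
fibres map birationally onto their images in $M$. It has a section $s$
lying over $[\ell]$.

The family of lines over $S$ is pointed by $y$, so we may use the
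notation of section 2, with $\eta$ the class of a fibre of $p$. The
lines parametrized by $s$ or by a general fibre are free, and every
curve in $S$ meets $s$ or the general fibre. Hence
$R^1\pi_*\cN(-\sigma)$ has finite length. The sheaf
$\cV=\pi_*\cN(-\sigma)$ is reflexive, so it is locally free, and
$$\cV|_s\simeq\O(-1)^d,\qquad
\cV|_{\Gamma_y}\simeq\O(2)\oplus\O(1)^{d-1}.$$
The tangent map $T_p\to\cV$ vanishes nowhere on a general fibre. By the
immersion property, it vanishes nowhere on $s$, where its image is a
summand $\O(-1)$. Therefore $s^2=-1$, and the cokernel of this map is
torsion free. Write the cokernel as $Q(s)$.

The sheaf $Q$ is trivial on $s$ and on the general fibre. So $c_1(Q)=0$,
$p_*Q(-s)=0$, and $R^1p_*Q(-s)$ has finite length. Riemann--Roch gives
$\ch_2(Q)=\chi(Q(-s))\leq0$. As $c_1(T_p)^2=0$, we find
$$\ch_2(R\pi_*\cN(-\sigma))\leq\ch_2(\cV)=\ch_2(Q)-\frac{d-1}{2}
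\leq-\frac{d-1}{2}.$$
Since $s$ is contracted in $M$, we have $\lambda\equiv\lambda_0(s+\eta)$
and $\kappa\equiv j(s+\eta)$. With $\psi=\kappa-2\eta$, this gives
$\lambda\psi=\lambda_0(j-2)$ and $\psi^2=j^2-4j$. By \eqref{grr2},
$$T(\ch_3(X))\leq-\frac{d-1}{2}-\frac{\lambda_0(j-2)}{2}
-\frac{(d-4)(j^2-4j)}{12}.$$
The right hand side is $-(d+5)/6$ if $j=2$, and $-1$ if $(d,j)=(1,3)$.
But the left hand side is the degree of $\ch_3(X)$ on the cycle
$f_*[U]$, which is effective or zero. This is a contradiction.
\end{proof}

\begin{Thm}\label{class}
Let $X$ be a $3$-Fano manifold of Picard number one which is covered by
lines for an ample and globally generated line bundle $A$. Then $(X,A)$
is a weighted complete intersection.

Moreover, a non-degenerate manifold $X\subset\p^N$ of Picard number one
covered by lines is $3$-Fano if and only if it is a complete
intersection whose degrees $d_j$ satisfy $\sum d_j^3\leq N$.
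\end{Thm}
\begin{proof}
Put $n=\dim X$. Fix a covering family of lines and a component $C$ of
$\cC_x$, of dimension $d$. By Lemma \ref{veronese}, $C$ is linear or as
in Thm. \ref{main} ii). In the second case it is a prime Fano manifold
of coindex $e=c\leq(d+1)/6$. It is then covered by lines and conically
connected by Lemma \ref{span}, and it is a complete intersection by
Thm. \ref{ci}. In the first case we put $e=0$.

In both cases Prop. \ref{irr} applies with $\theta=0$, so $\cC_x=C$. By
Prop. \ref{HM}, $C$ spans $\p^{n-1}$. If $C$ is linear, then $X$ has
index $n+1$, so $(X,A)=(\p^n,\O(1))$. Otherwise Prop. \ref{rec} gives
the first assertion.

Suppose now that $X\subset\p^N$ is $3$-Fano, with $A=\O_X(1)$. Then $X$
is prime, of coindex $n-1-d=\codim C$. This is at most $e$, because $C$
is a non-degenerate complete intersection of coindex $e$. As
$n>d\geq4e-1$, Thm. \ref{ci} shows that $X$ is a complete intersection.
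The condition on the degrees and the converse both follow from
$k!\,\ch_k(X)=(N+1-\sum d_j^k)A^k$.
\end{proof}

Theorem \ref{class} fails for $2$-Fano manifolds in arbitrarily large
dimension, as the Grassmannians of $k$-dimensional subspaces of
$\C^{2k+1}$ show (see \cite{AC}). Theorem \ref{main} and Corollary
\ref{inductive} need no assumption on the Picard number or on lines.
This leads to the following problem.
\medskip

{\em Question:} Does every $3$-Fano manifold have Picard number one,
and is it covered by rational curves of degree one for the ample
generator?

\end{document}
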